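\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SP}{Sp}
\def\bC{{\bf C}}
\def\bR{{\bf R}}
\def\bH{{\bf H}}
\def\cp{{\bf C}{\bf P}}
\def\cd{{\cal D}}
\def\ch{{\cal H}}
\def\cj{{\cal J}}
\def\co{{\cal O}}
\def\cq{{\cal Q}}
\def\dbar{\overline\partial}
\newcommand{\lie}[1]{\mathfrak{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\bproof}{\noindent{\it Proof: }}
\newcommand{\eproof}{\ q.~e.~d. \vspace{0.2in}}

\begin{document}

\title{Deformations in the Large\\ of Hypercomplex Nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}: Let $M$ be a compact quotient of a simply connected nilpotent Lie group with a left-invariant hypercomplex structure. We prove that every deformation of this structure, small or large, is isomorphic to an invariant hypercomplex structure. The same holds when it is deformed as a quaternionic structure. No condition is placed on the group, the lattice or the initial structure. The main step is to show that a limit of complex nilmanifolds is always a complex nilmanifold. We also describe the resulting components of the Teichm\"uller space, and make them explicit for the Heisenberg groups.

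\

\noindent Keywords: nilmanifold, hypercomplex, quaternionic, twistor space, deformation in the large, Heisenberg group.

\

\noindent AMS Subject Classification: Primary 32G07. Secondary 32G05, 53C26, 32L25, 22E25.

\section{Introduction}

Nilpotent Lie groups are one of the main sources of compact hypercomplex manifolds. Let $G$ be a simply connected nilpotent Lie group with Lie algebra $\lie g$, let $\Gamma$ be a lattice, and put $M=\Gamma\backslash G$. A left-invariant complex, hypercomplex or quaternionic structure on $G$ descends to $M$, where it is called {\it invariant}. We call a structure on $M$ {\it standard} if a diffeomorphism carries it to an invariant one. This article asks whether one can leave the standard structures by a deformation.

Grantcharov, Pedersen and Poon \cite{GPP} studied this question for a quotient $X$ of $H_{4m+1}\times\bR^3$, where $H_{4m+1}$ is the Heisenberg group. They found $6m^2+11m+12$ unobstructed hypercomplex parameters and $6m^2+11m+9$ quaternionic ones. They also showed that the small quaternionic deformations of $X$ are hypercomplex and invariant. We extend this last result to all hypercomplex nilmanifolds and to deformations of any size. Spaces of structures on $M$ are always given the $C^\infty$ topology.

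\begin{theorem}\label{theorem1}
The standard hypercomplex structures form an open and closed subset of the space of all hypercomplex structures on $M$. In particular, if one member of a smooth family of compact hypercomplex manifolds over a connected base is a nilmanifold with invariant structure, then so is every member.
\end{theorem}

The proof passes through the same problem for complex structures. There, openness is known. Rollenske \cite{Rol1} reduced it to the conjecture that invariant forms compute Dolbeault cohomology, and Hasegawa, Sillari and Tomassini \cite{HST} recently proved that conjecture. Closedness was proved by Catanese for tori and certain torus bundles \cite{Cat}. Rollenske \cite{Rol2} proved it for classes of nilmanifolds having a tower of torus bundles compatible with every invariant complex structure. See \cite{Wehler} for a recent account. Such towers do not exist in general, and we do not use them. In Section 3 we show that an equivariant holomorphic map from the universal cover of $M$ to a homogeneous space of the complexified group cannot be degenerate. In Section 4 this gives the general statement.

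\begin{theorem}\label{theorem2}
The standard complex structures form an open and closed subset of the space of all complex structures on $M$. Thus every deformation in the large of a complex nilmanifold is a complex nilmanifold.
\end{theorem}

Applied to the sphere of complex structures of a hypercomplex manifold, Theorem \ref{theorem2} produces one diffeomorphism for each point of the sphere. We use the twistor space to show that these diffeomorphisms coincide.

\begin{theorem}\label{theorem3}
Let $(I_1,I_2,I_3)$ be any hypercomplex structure on $M$. If the complex structure $I_1$ is standard, then $(I_1,I_2,I_3)$ is standard.
\end{theorem}

For tori this is the theorem of Pipitone Federico and Verbitsky \cite{PV}, whose proof likewise rests on Catanese's theorem for the fibres of the twistor space. Theorem \ref{theorem1} follows at once from Theorems \ref{theorem2} and \ref{theorem3}. Under a quaternionic deformation the twistor space could a priori lose its projection to $\cp^1$. We show that it does not.

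\begin{theorem}\label{theorem4}
Let $\dim M=4n\geq 8$. The standard quaternionic structures form an open and closed subset of the space of all quaternionic structures on $M$. Each of them is spanned by a standard hypercomplex structure, which is unique up to a constant rotation.
\end{theorem}

In Section 5 we turn to moduli. By the Teichm\"uller space we mean the space of all structures of a given kind on $M$, modulo the diffeomorphisms homotopic to the identity. Let $\ch(\lie g)$ be the real algebraic set of invariant hypercomplex structures.

\begin{theorem}\label{theorem5}
The quotient $\ch(\lie g)/\Ad G$ is a union of connected components of the hypercomplex Teichm\"uller space of $M$. For $\dim M\geq 8$, its quotient by $\SO(3)$ is a union of connected components of the quaternionic Teichm\"uller space.

If $G=H_{4m+1}\times\bR^3$, $m\geq1$, and $\Gamma$ is any lattice, these two quotients are manifolds of dimensions $6m^2+11m+12$ and $6m^2+11m+9$. In this case every deformation, small or large, is obtained by moving $\Gamma$ by an automorphism of $G$.
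\end{theorem}

The two dimensions agree with \cite{GPP}. The last sentence disagrees with the second assertion of \cite[Theorem 5]{GPP}, and Remark \ref{correction} locates the discrepancy.

\section{Basic Constructions}

\subsection{Nilmanifolds and markings}\label{markings}

Let $\dim M=2N$, and let $dg$ be an invariant volume form. Let $U$ be the complex unipotent group with Lie algebra $\lie u=\lie g\otimes\bC$. We use the following parts of Malcev's theory \cite[Chapter II]{Rag}. The group $\Gamma$ is Zariski dense in $G$ and in $U$. A homomorphism from $\Gamma$ to a simply connected nilpotent group extends uniquely to $G$. The Zariski closure in $G$ of a normal subgroup of $\Gamma$ is connected and normal, and the image of $\Gamma$ in the quotient is a lattice.

Structures on $M$ are identified with their lifts to $G$. The word {\it equivariant} always refers to $\Gamma$. A continuous equivariant map $G\to G$ has the form $x\mapsto x\exp h(x)$ with $h:M\to\lie g$. It covers a map of $M$ homotopic to the identity, hence of degree one. Therefore
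\begin{equation}\label{onto}
\mbox{every continuous equivariant map $G\to G$ is surjective.}
\end{equation}

Let $\cd$ be the group of equivariant diffeomorphisms of $G$, and $\cd_e$ the subgroup fixing the identity $e$. A {\it marking} of a structure on $M$ is an element $\phi\in\cd_e$ which carries it to an invariant structure. Automorphisms of $\Gamma$ extend to $G$, and both automorphisms and right translations permute the left-invariant structures. Hence a structure is standard if and only if it has a marking.

\subsection{Triangular coordinates}\label{coordinates}

Fix a Hermitian product on $\lie u$. Let $\lie q\subset\lie u$ be a complex subalgebra of codimension $d$, and put $Q=\exp\lie q$ and $Y=U/Q$. By nilpotency there is a chain of subalgebras
\[
\lie u=\lie q_0\supset\lie q_1\supset\dots\supset\lie q_{2N}=0,\qquad \lie q_d=\lie q,
\]
each an ideal of codimension one in the previous one. Put $Q_j=\exp\lie q_j$. A unitary basis with $e_j\in\lie q_{j-1}\cap\lie q_j^\perp$ is called {\it adapted} to $\lie q$. Every $g\in U$ is uniquely a product $\exp(z_1e_1)\cdots\exp(z_{2N}e_{2N})$, where recursively
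\begin{equation}\label{recursion}
z_j(g)=\big\langle\log\big(\exp(-z_{j-1}e_{j-1})\cdots\exp(-z_1e_1)\,g\big),\,e_j\big\rangle .
\end{equation}
The functions $z_1,\dots,z_j$ identify $U/Q_j$ with $\bC^j$. Since $z_j(gh)=z_j(g)+z_j(h)$ for $h\in Q_{j-1}$, the action of $U$ on $Y=\bC^d$ has the form
\begin{equation}\label{triangular}
z_j(gy)=z_j(y)+P_j\big(g;z_1(y),\dots,z_{j-1}(y)\big).
\end{equation}
By (\ref{recursion}) and the Campbell--Hausdorff formula, $z_j$ and $P_j$ are polynomials. Their degrees are bounded in terms of $N$, and their coefficients depend continuously on the adapted basis. By (\ref{triangular}), $U$ preserves $dz_1\wedge\dots\wedge dz_d$ and the Euclidean volume form $dv$.

Now let $d=N$ and let $\iota:G\to Y$ be the map $g\mapsto gQ$. Then
\begin{equation}\label{delta}
\iota^*dv=\delta\,dg
\end{equation}
for a constant $\delta$ which depends continuously on the adapted basis. We have $\delta\neq0$ exactly when $\lie q\cap\lie g=0$, that is, when $\lie q$ is the space of $(0,1)$-vectors of an invariant complex structure. The next lemma is due to \cite{HRSTW}; we include a short proof.

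\begin{lemma}\label{orbit}
If $\delta\neq0$, then $\iota$ is a biholomorphism for this complex structure.
\end{lemma}
\bproof
Let $\Delta(y)$ be the determinant of the infinitesimal action $\lie g\to T_yY$. It is a real polynomial on $Y$, and it is $G$-invariant because $\det\Ad g=1$. The orbit $\iota(G)$ is open, so $\Delta$ is a non-zero constant. Hence all orbits are open and there is only one. Thus $\iota$ is a covering of $\bC^N$, and so a diffeomorphism. Its differential is complex linear at $e$, hence everywhere.
\eproof

In particular, a standard complex structure has trivial canonical bundle. The uniqueness statement below also follows from \cite[Theorem A]{Wehler}.

\begin{lemma}\label{liouville}
There is a finite-dimensional unipotent $U$-module $V$ with the following properties. Let $J$ be any standard complex structure and $\phi$ a marking of $J$.
\begin{itemize}
\item[{\rm (a)}] Every equivariant $J$-holomorphic map $s:G\to V$ satisfies $s(x)=\phi(x)\cdot s(e)$.
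\item[{\rm (b)}] One of these maps is an injective immersion.
\end{itemize}
Consequently the marking of a standard complex structure is unique.
\end{lemma}
\bproof
Let $V_0$ be the span of the right translates of all polynomials on $U$ whose degree is at most the bound found above. It is a finite-dimensional unipotent module. Put $V=V_0^N$. To prove (a) and (b) we may assume that $J$ is invariant and $\phi$ is the identity. Let $\lie q$ be the space of $(0,1)$-vectors.

The function $h(x)=x^{-1}\cdot s(x)$ is defined on $M$. Its derivative along a left-invariant field $\eta\in\lie q$ is $-\eta\cdot h$. In a triangular basis of $V$, the derivative $\eta h_i$ is therefore a constant linear combination of $h_1,\dots,h_{i-1}$. If these are constant, so is $\eta h_i$. As $\int_M\eta h_i\,dg=0$, the function $h_i$ is then holomorphic on $M$, hence constant. This proves (a) by induction.

For $j\leq N$ let $s_j(x)\in V_0$ be the polynomial $g\mapsto z_j(gx)$. Then $s=(s_1,\dots,s_N)$ is equivariant and holomorphic, and evaluation at $g=e$ recovers $\iota$. This proves (b). For this $s$ the map $g\mapsto g\cdot s(e)$ is injective on $G$, so (a) determines the marking.
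\eproof

\subsection{Twistor spaces}\label{twistor}

We recall some facts from \cite{Salamon} and \cite{PP}. Let $N=2n$. For $n\geq2$, a quaternionic structure is a subbundle $\cq\subset\End TM$ which is locally spanned by three almost complex structures satisfying the quaternion relations, and which is preserved by a torsion-free connection. The elements of square $-1$ in $\cq$ form a 2-sphere bundle $W$, the twistor space. The connection defines an integrable complex structure on $W$ which depends only on $\cq$. Exactly one of the connections preserves $dg$, and it varies continuously with $\cq$. The involution $\tau(I)=-I$ is anti-holomorphic.

The fibre over $x$ is a rational curve, called a twistor line, with normal bundle $\co(1)^{2n}$. Its normal space at $I$ is $T_xM$ with the complex structure $I$. The holomorphic sections of the normal bundle are the maps $I\mapsto v+Iw$ with $v,w\in T_xM$. This has the following consequence.

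\begin{lemma}\label{even}
Regard a holomorphic section of the normal bundle of a twistor line as a map to $T_xM$. If it takes equal values at antipodal points, it is constant.
\end{lemma}

A hypercomplex structure, for any $n\geq1$, has a twistor space $W=M\times S^2$ with the same properties. In this case the projection $p:W\to S^2=\cp^1$ is holomorphic. Its fibre $X_a$ over $a$ is $M$ with the complex structure $I_a=a_1I_1+a_2I_2+a_3I_3$.

\section{Equivariant Holomorphic Maps}

In this section $J$ is an arbitrary complex structure on $M$, not assumed to be standard. Our aim is the following result.

\begin{proposition}\label{dominant}
Let $\lie q\subset\lie u$ be any complex subalgebra. Every equivariant $J$-holomorphic map $F:G\to Y=U/Q$ is a submersion at some point.
\end{proposition}

A degenerate $F$ has differential invariants, and these define a meromorphic fibration of $(M,J)$ over a projective manifold. The topology of $M$ restricts such fibrations enough to reduce the problem to an Abelian group. The first step is modelled on Ueno's study of subvarieties of tori \cite{Ueno} and on the differential approach to Ax--Schanuel theorems \cite{BCFN}.

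\subsection{The Abelian case}

\begin{lemma}\label{abelian}
If $Q$ contains $[U,U]$, then $F$ is surjective.
\end{lemma}
\bproof
Here $Y$ is a vector space. If $\ell:G\to Y$ is the natural homomorphism, then $F(\gamma x)=F(x)+\ell(\gamma)$. The set $\ell(\Gamma)$ spans $\ell(G)$ over $\bR$ and $Y$ over $\bC$. Suppose that the real part of a complex linear form $\lambda$ vanishes on $\ell(G)$. Then the real part of $\lambda\circ F$ is a pluriharmonic function on $M$. Hence $\lambda\circ F$ is constant, $\lambda$ vanishes on $\ell(\Gamma)$, and $\lambda=0$. It follows that $\ell(G)=Y$.

Since $F-\ell$ is $\Gamma$-invariant, we can now choose a smooth $h:M\to\lie g$ with $\ell(\exp h)=F-\ell$. Then $F(x)=\ell(x\exp h(x))$, and (\ref{onto}) completes the proof.
\eproof

\subsection{Fibrations over K\"ahler manifolds}

Let $\nu:\hat M\to(M,J)$ be a proper modification with $\hat M$ smooth, so that $\pi_1(\hat M)=\Gamma$. Let $\pi:\hat M\to B$ be a holomorphic surjection with connected fibres onto a compact K\"ahler manifold, possibly a point. Let $B^0$ be the set of regular values and put $M^0=\pi^{-1}(B^0)$. Then $M^0\to B^0$ is a smooth fibre bundle and $\pi_1(M^0)\to\Gamma$ is onto. So the image $\Gamma_\pi$ in $\Gamma$ of the fundamental group of a regular fibre is a normal subgroup. Let $G_\pi$ be its Zariski closure in $G$.

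\begin{lemma}\label{kahler}
The group $G_\pi$ contains $[G,G]$.
\end{lemma}

The proof uses the principle that nilpotent quotients of K\"ahler groups are governed by the Albanese map \cite{Campana}. We derive the form we need from the $dd^c$-lemma \cite{DGMS}.

\vspace{0.1in}
\bproof
Put $G'=G/G_\pi$, let $\Gamma'$ be the image of $\Gamma$, and put $M'=\Gamma'\backslash G'$. We must show that $G'$ is Abelian.

{\it Step 1: $\Gamma\to\Gamma'$ factors through $\pi_1(B)$.} The homomorphism $\pi_1(M^0)\to\Gamma'$ factors through $\pi_1(B^0)$. The kernel of $\pi_1(B^0)\to\pi_1(B)$ is normally generated by boundaries of small holomorphic discs which meet $B\setminus B^0$ only at their centres. Since $\pi$ is proper and surjective, the preimage of such a disc contains a germ of a curve which maps non-constantly to the germ of the disc at its centre. Thus a positive power of the boundary loop lifts to a loop in $M^0$ which is contractible in $\hat M$. As $\Gamma'$ is torsion-free, the boundary loop has trivial image in $\Gamma'$.

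Since $M'$ is aspherical, there is a smooth map $D:B\to M'$ such that $D\circ\pi$ is homotopic to $\varpi\circ\nu$, where $\varpi:M\to M'$ is the natural fibre bundle. Every such $D$ is surjective. Indeed, lifting the homotopy gives $D\circ\pi=\varpi\circ\nu'$, where $\nu'$ is homotopic to $\nu$ and so has degree one.

{\it Step 2: a good choice of $D$.} Let $A$ be the pull-back by $D$ of the Maurer--Cartan form, so that $dA+\frac12[A,A]=0$. Let $\lie c_1=\lie g'$ and $\lie c_{i+1}=[\lie g',\lie c_i]$. Suppose that $d^cA\equiv0$ modulo $\lie c_i$, as is trivially true for $i=1$. Then
\[
dd^cA=[d^cA,A]\equiv0\pmod{\lie c_{i+1}}.
\]
The $dd^c$-lemma gives $\psi:B\to\lie c_i$ with $d^cA\equiv d^cd\psi$ modulo $\lie c_{i+1}$. Replacing $D$ by $D\exp(-\psi)$ changes $A$ to $A-d\psi$ modulo $\lie c_{i+1}$. After finitely many steps $d^cA=0$. By Hodge theory,
\[
A=A_0+d^cu,
\]
where $A_0$ is harmonic and $u$ is a function with values in $\lie g'$.

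{\it Step 3: the rank of $D$.} Let $C$ be a component of a general fibre of the Albanese map of $B$ onto its image. It is a compact complex manifold on which $A_0$ vanishes. If $A|_C\equiv0$ modulo $\lie c_i$, then $dd^cu=-\frac12[A,A]\equiv0$ modulo $\lie c_{i+1}$ on $C$. So $u|_C$ is constant modulo $\lie c_{i+1}$, and $A|_C\equiv0$ modulo $\lie c_{i+1}$. By induction $D$ is constant on $C$. The Albanese torus has real dimension $b_1(B)$. Hence the rank of $D$ is at most $b_1(B)$ on a dense set, and therefore everywhere. By Sard's theorem $\dim G'\leq b_1(B)$.

Finally, a non-zero homomorphism $\pi_1(B)\to\bR$ pulls back to a non-zero homomorphism $\Gamma\to\bR$ which kills $\Gamma_\pi$. Its extension to $G$ kills $G_\pi$. Thus $b_1(B)\leq\dim G'/[G',G']$, and $G'$ is Abelian.
\eproof

\subsection{Differential invariants}

We now prove Proposition \ref{dominant}. Take triangular coordinates on $Y$ and put $f_j=z_j\circ F$. If the proposition fails, there is an $r$ with
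\[
df_1\wedge\dots\wedge df_r\not\equiv0,\qquad df_1\wedge\dots\wedge df_{r+1}\equiv0.
\]
Lemma \ref{abelian}, applied to $Q_1$, shows that $r\geq1$. Replacing $Q$ by $Q_{r+1}$, we assume that $\dim Y=r+1$.

Let $G^0\subset G$ be the set where $df_1\wedge\dots\wedge df_r\neq0$. It is $\Gamma$-invariant. Its complement is a proper analytic subset, so it is connected and dense. Near each of its points,
\[
f_{r+1}=w(f_1,\dots,f_r)
\]
for a unique holomorphic germ $w$. Thus $F$ is locally a submersion onto the graph of $w$. For each multi-index $\alpha$ put $w_\alpha=(\partial^\alpha w)(f_1,\dots,f_r)$. These functions are holomorphic on $G^0$. The coefficients of $dw_\alpha$ with respect to $df_1,\dots,df_r$ are the derivatives of the next order. By Cramer's rule and induction, all $w_\alpha$ are meromorphic on $G$.

Let $Y^{(l)}$ be the affine space of $l$-jets of graphs $z_{r+1}=w(z_1,\dots,z_r)$. By (\ref{triangular}), $U$ carries graphs to graphs and acts algebraically on $Y^{(l)}$. The map
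\[
F^{(l)}=\big(f_1,\dots,f_r,(w_\alpha)_{|\alpha|\leq l}\big):G^0\to Y^{(l)}
\]
is equivariant.

An element $\xi\in\lie u$ induces a vector field $\xi_Y=\sum b_i\,\partial/\partial z_i$ on $Y$, whose coefficients depend only on $z_1,\dots,z_r$. Put
\[
\chi_\xi=b_{r+1}-\sum_{i\leq r}b_i\,\partial_iw .
\]
We regard $\chi_\xi$ and its derivatives as holomorphic functions on $G^0$. We have $\chi_\xi(x)=0$ exactly when $\xi_Y(F(x))$ lies in the image of $dF_x$. Hence the complex subspace
\[
\lie s=\{\xi\in\lie u:\chi_\xi\equiv0\}
\]
is invariant under $\Ad\Gamma$. By Zariski density it is an ideal. Put $S=\exp\lie s$, and let $F'$ be the composition of $F$ with the projection $Y\to Y'=U/SQ$. The fibres of this projection are the orbits of $S$.

Fix $x\in G^0$. As $l$ grows, the subspaces
\begin{equation}\label{kernel}
\{\xi\in\lie u:\partial^\alpha\chi_\xi(x)=0\mbox{ for }|\alpha|\leq l\}
\end{equation}
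decrease, and their intersection is $\lie s$ by analytic continuation. Fix $l$ for which (\ref{kernel}) equals $\lie s$. The equality then holds for all $x$ outside a proper analytic subset of $G^0$. Let $j^lw$ denote the $l$-jet of $w$, as a function of $z_1,\dots,z_r$. By the prolongation formula \cite[Theorem 2.36]{Olver}, the value at $F^{(l)}(x)$ of the field induced by $\xi$ on $Y^{(l)}$ is
\begin{equation}\label{prolong}
\sum_{i\leq r}b_i\,\partial_i(j^lw)+\sum_{|\alpha|\leq l}\partial^\alpha\chi_\xi(x)\,\frac{\partial}{\partial w_\alpha}.
\end{equation}
Suppose that (\ref{prolong}) equals $dF^{(l)}(v)$ for a tangent vector $v$ at $x$. Then $df_i(v)=b_i$ for $i\leq r$, so $dF^{(l)}(v)$ is the first sum, and the second sum vanishes. For general $x$ this gives $\xi\in\lie s$, while $dF(v)=\xi_Y(F(x))$. We have shown that at a general point
\begin{equation}\label{implication}
dF^{(l)}(v)\mbox{ is tangent to the $U$-orbit}\quad\Longrightarrow\quad dF'(v)=0.
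\end{equation}

Let $\Sigma$ be the Zariski closure of $F^{(l)}(G^0)$. It is irreducible and invariant under $\Gamma$, hence under $U$. By Rosenlicht's theorem \cite{Ros}, a dense invariant open subset of $\Sigma$ has a geometric quotient. So there are $U$-invariant rational functions $h_1,\dots,h_t$ on $\Sigma$ such that, at a general point, the common kernel of the $dh_i$ is the tangent space to the orbit. The functions $h_i\circ F^{(l)}$ are meromorphic on $G$ and $\Gamma$-invariant. They define a meromorphic map from $(M,J)$ to $(\cp^1)^t$. Resolution of singularities and Stein factorization give maps $\nu:\hat M\to M$ and $\pi:\hat M\to B$ as in Lemma \ref{kahler}, with $B$ projective, such that these functions are pulled back from $B$.

Regard $F'$ as a holomorphic map on the universal cover of $\hat M$. By (\ref{implication}), $dF'$ vanishes on $\ker d\pi$ at a general point. By continuity it does so at every point over $B^0$. Hence $F'$ is constant on each component of the preimage of a regular fibre. Such a component is preserved by $\Gamma_\pi$, so $\Gamma_\pi$ fixes a point of $Y'$. Stabilizers are complex algebraic subgroups. By Lemma \ref{kahler} the normal subgroup $[U,U]$ fixes this point, and therefore $[U,U]\subset SQ$.

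By Lemma \ref{abelian}, $F'$ is surjective. It is then a submersion on a non-empty open set, and so at a point $x\in G^0$. By the definition of $\lie s$, the image of $dF_x$ also contains the tangent space to the fibre of $Y\to Y'$. Thus $F$ has rank $r+1$ at $x$. This contradiction completes the proof of Proposition \ref{dominant}.

\section{Deformation Theory}

\subsection{Small deformations}

We use the case $p=0$ of the following theorem \cite[Theorem 1.1]{HST}: {\it for every invariant complex structure on $M$, the inclusion of the invariant forms induces an isomorphism on Dolbeault cohomology in each bidegree $(p,q)$.} For Abelian complex structures, which suffice for the Heisenberg case in Section 5, it was already known from \cite{CF}.

In this subsection $(W,\cj)$ is either $M$ with an invariant complex structure, or the twistor space $M\times S^2$ of an invariant hypercomplex structure. Choose a Hermitian metric on $W$ whose lift is $G$-invariant. In the second case choose it $\tau$-invariant as well. Averaging coefficients over $M$ in an invariant frame decomposes any tensor as
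\[
\varphi=\varphi_0+\varphi',
\]
where $\varphi_0$ is $G$-invariant and $\varphi'$ has mean zero. Left-invariant vector fields preserve $dg$, so invariant differential operators such as $\dbar$ and $\dbar^*$ respect this decomposition. Let $\Theta$ be the holomorphic tangent bundle of $W$.

\begin{lemma}\label{acyclic}
The $\dbar$-complex of $\Theta$-valued $(0,*)$-forms of mean zero is exact.
\end{lemma}
\bproof
Let $W=M$. For scalar forms the statement is the theorem just quoted. By (\ref{triangular}), the field $\partial/\partial z_j$ is $G$-invariant modulo the fields $\partial/\partial z_i$ with $i>j$. So $\Theta$ has an invariant holomorphic filtration whose quotients are trivialized by invariant holomorphic sections. The long exact sequences give the result.

Let $W=M\times S^2$. The normal bundle of $X_a$ is invariantly trivial, so the same argument applies to forms on $X_a$ with values in $\Theta|_{X_a}$. The fibrewise Laplacians are therefore invertible on forms of mean zero, and their inverses depend smoothly on $a$. Hence the complex ${\cal R}$ of smooth families of such forms is exact. It remains exact when tensored with a smooth line bundle on $S^2$. In the complex of the lemma, the forms divisible by a $(0,1)$-form from $S^2$ make up a subcomplex isomorphic to a shift of ${\cal R}\otimes\Lambda^{0,1}S^2$. The quotient is ${\cal R}$, and the lemma follows.
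\eproof

For $W=M$ the next statement is the known openness theorem \cite{Rol1}, \cite{HST}.

\begin{lemma}\label{small}
If a complex structure $\cj'$ on $W$ is close enough to $\cj$, there is a diffeomorphism $f$ close to the identity such that $f^*\cj'$ is $G$-invariant. If $\tau$ is anti-holomorphic for $\cj'$, then $f$ can be chosen to commute with $\tau$.
\end{lemma}
\bproof
We use Kuranishi's gauge \cite{Kur}. For a small vector field $\eta$ let $f_\eta(x)=\exp_x\eta(x)$, and let $\varphi$ be the $\Theta$-valued $(0,1)$-form which represents $f_\eta^*\cj'$. There is a unique small $\eta$, orthogonal to the holomorphic fields, for which $\dbar^*\varphi=0$. It is smooth, and $\varphi\to0$ in $C^1$ as $\cj'\to\cj$. If the isometry $\tau$ is anti-holomorphic for both structures, then $\tau_*\eta$ satisfies the same conditions as $\eta$. So $\tau_*\eta=\eta$, and $f=f_\eta$ commutes with $\tau$.

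Integrability reads $\dbar\varphi+\frac12\{\varphi,\varphi\}=0$. Since $\{\varphi_0,\varphi_0\}$ is invariant,
\[
\dbar\varphi'=-\tfrac12\{\varphi+\varphi_0,\varphi'\}',\qquad\dbar^*\varphi'=0 .
\]
By Lemma \ref{acyclic} no non-zero harmonic form has mean zero. The elliptic estimate in Sobolev norms gives
\[
\|\varphi'\|_1\leq C_1\|\dbar\varphi'\|_0\leq C_2\|\varphi\|_{C^1}\|\varphi'\|_1 .
\]
Hence $\varphi'=0$ when $\cj'$ is close enough to $\cj$.
\eproof

\subsection{Convergence}

\begin{proposition}\label{limit}
Let $J_k$ be standard complex structures on $M$ which converge to a complex structure $J$. Then $J$ is standard, and the markings $\phi_k$ of $J_k$ converge smoothly to the marking of $J$.
\end{proposition}
\bproof
Markings are unique, so it suffices to prove the statement along a subsequence of any given subsequence. We pass to subsequences freely.

Let $\lie q^k$ be the space of $(0,1)$-vectors of the invariant structure $\phi_{k*}J_k$, and choose a basis adapted to it. These unitary bases converge to a basis adapted to a subalgebra $\lie q$ of codimension $N$. The polynomials $P^k_j$, the maps $\iota^k:G\to\bC^N$ and the constants $\delta^k$ of Section \ref{coordinates} converge to the corresponding objects $P_j$, $\iota$ and $\delta$. The essential point is to show that $\delta\neq0$.

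By Lemma \ref{orbit}, the map $F^k=\iota^k\circ\phi_k=(f^k_1,\dots,f^k_N)$ is a biholomorphism from $(G,J_k)$ to $\bC^N$. It satisfies $F^k(e)=0$ and
\begin{equation}\label{automorphy}
f^k_j(\gamma x)=f^k_j(x)+P^k_j\big(\gamma;f^k_1(x),\dots,f^k_{j-1}(x)\big).
\end{equation}
By interior elliptic estimates, a locally bounded sequence of $J_k$-holomorphic functions has a subsequence converging smoothly on compact sets to a $J$-holomorphic function.

Suppose that $f^k_1,\dots,f^k_{j-1}$ converge. Choose a compact set $K\subset G$ whose interior maps onto $M$, and put $m_k=\max_K|f^k_j|$. By (\ref{automorphy}), $|f^k_j|\leq m_k+O(1)$ on every compact set. If $m_k\to\infty$, then $f^k_j/m_k$ converges to a holomorphic function which vanishes at $e$ and has maximum modulus one on $K$. By (\ref{automorphy}) this function is $\Gamma$-invariant, which is impossible as $M$ is compact. So $m_k$ is bounded and $f^k_j$ converges. By induction, $F^k$ converges to an equivariant $J$-holomorphic map $F:G\to U/Q=\bC^N$.

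By Proposition \ref{dominant}, the form $\Omega=df_1\wedge\dots\wedge df_N$ is not identically zero. The argument of Hurwitz's theorem shows that it has no zeros. Indeed, evaluate $\Omega^k=df^k_1\wedge\dots\wedge df^k_N$ on the frame of a small $J$-holomorphic chart. For large $k$ this gives a nowhere vanishing function, because $T^{1,0}_J$ is transverse to $T^{0,1}_{J_k}$. These functions converge uniformly to the Jacobian of $F$. If the Jacobian had a zero, it would have positive winding number around the boundary of some holomorphic disc. So would the approximating functions, which is absurd.

Thus $F^*dv$ is a volume form on $M$. Since $\phi_k$ has degree one, (\ref{delta}) gives
\[
\delta\int_Mdg=\lim_k\int_M\phi_k^*(\delta^kdg)=\lim_k\int_M(F^k)^*dv=\int_MF^*dv\neq0 .
\]
So $\lie q$ defines an invariant complex structure, and $\iota$ is a biholomorphism. The map $\phi=\iota^{-1}\circ F$ is an equivariant local biholomorphism which fixes $e$. It induces a covering of $M$ of degree one, so it is a marking of $J$. Finally, the diffeomorphisms $\iota^k$ converge to the diffeomorphism $\iota$. Hence $\phi_k=(\iota^k)^{-1}\circ F^k$ converges to $\phi$.
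\eproof

Lemma \ref{small} with $W=M$ and Proposition \ref{limit} together prove Theorem \ref{theorem2}.

\subsection{Hypercomplex deformations}

We prove Theorem \ref{theorem3}. Let $(I_1,I_2,I_3)$ be a hypercomplex structure with $I_1$ standard. The sphere is connected, so every $I_a$ is standard by Theorem \ref{theorem2}. Let $\phi_a$ be its marking. By Proposition \ref{limit}, $\phi_a$ and all its derivatives depend continuously on $a$. By uniqueness, $\phi_{-a}=\phi_a$.

Fix $\xi\in\lie g$ and define vector fields on $G$ by
\[
\xi_a(x)=\frac{d}{dt}\Big|_{t=0}\phi_a^{-1}\big(\exp(t\xi)\,\phi_a(x)\big).
\]
Together they form a continuous section $\Xi$ of the holomorphic vector bundle $\ker dp$ over $G\times S^2$. By Lemma \ref{liouville}(a), every equivariant $I_a$-holomorphic map $s:G\to V$ satisfies
\begin{equation}\label{generator}
ds(\xi_a)=\xi\cdot s .
\end{equation}

These maps are the holomorphic sections over $X_a$ of the flat bundle $E\to W$ associated with the $\Gamma$-module $V$. By Grauert's semicontinuity and base change theorems \cite{GR}, $h^0(X_a,E)$ is constant outside a finite subset of $\cp^1$, and for $b$ outside this subset every section over $X_b$ extends to a neighbourhood of $X_b$. Extend in this way the immersion given by Lemma \ref{liouville}(b). The extension $s$ is an immersion along the fibres near each point of $G\times\{b\}$. There (\ref{generator}) is an injective linear system for $\Xi$ with holomorphic coefficients. Therefore $\Xi$ is holomorphic away from finitely many fibres. Being continuous, it is holomorphic everywhere.

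Along a twistor line, $\ker dp$ is isomorphic to the normal bundle. Since $\xi_{-a}=\xi_a$, Lemma \ref{even} shows that $\xi_a$ is independent of $a$. The point $\phi_a^{-1}(\exp\xi)$ is the image of $e$ under the time-one flow of $\xi_a$. Hence $\phi_a$ is independent of $a$, and it carries $I_1$, $I_2$ and $I_3$ simultaneously to invariant structures. This proves Theorem \ref{theorem3}.

The standard hypercomplex structures are thus the preimage of the standard complex structures under the continuous map $(I_1,I_2,I_3)\mapsto I_1$. Theorem \ref{theorem1} follows.

\subsection{Quaternionic deformations}

Let $n\geq2$. We need three lemmas. The first concerns only the nilpotent group $G$.

\begin{lemma}\label{algebraic}
Every invariant quaternionic structure is spanned by an invariant hypercomplex structure.
\end{lemma}
\bproof
Let $L$ be the twistor line over $e\in G$. For $a\in L$ let $\lie q_a\subset\lie u$ be the corresponding space of $(0,1)$-vectors. We must show that each $\lie q_a$ is a subalgebra.

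The action of $G$ on its twistor space gives a complex linear anti-homomorphism $\xi\mapsto\hat\xi$ from $\lie u$ to the holomorphic vector fields. Taking normal components along $L$ maps the trivial bundle $L\times\lie u$ onto $\co(1)^{2n}$, with kernel $\lie q_a$ at $a$. So the $\lie q_a$ form a holomorphic subbundle $\lie q$ of degree $-2n$, and we have a holomorphic bundle map
\[
\alpha:\lie q\to TL,\qquad\alpha_a(\xi)=\hat\xi(a).
\]
The kernel $\lie h_a$ of $\alpha_a$ is the isotropy subalgebra at $a$. It therefore suffices to prove that $\alpha=0$.

Suppose not, and let $L^0$ be the complement of the finite set where $\alpha$ vanishes. The action commutes with $\tau$, so $\overline{\lie h_a}=\lie h_{-a}$, and $L^0$ is preserved by the antipodal map. Let $h$ be a local holomorphic section of $\lie h$ over $L^0$, and let $\xi\in\lie q_a$. Differentiating the identity $\widehat{h(a)}(a)=0$ in the direction $\hat\xi(a)$ gives
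\begin{equation}\label{transport}
\partial_{\alpha(\xi)}h-[\xi,h(a)]\in\lie h_a .
\end{equation}

Consider the image of $\lie h_a$ in $\lie u/[\lie u,\lie u]$. Off a finite set these images form a subbundle, which is closed under differentiation by (\ref{transport}). They are therefore equal to one fixed subspace. This subspace is stable under conjugation. It is proper, because a proper subalgebra of a nilpotent Lie algebra does not map onto the abelianization. Hence there is a non-zero real form $\beta\in\lie g^*$ which vanishes on $\lie h_a$ for general $a$, and by continuity for all $a\in L^0$.

As $\lie q_a+\overline{\lie q_a}=\lie u$, the form $\beta$ is non-zero on every $\lie q_a$. Thus $\lie k=\lie q\cap\ker\beta$ is a subbundle over all of $L$, of rank $2n-1$ and degree $-2n$. It equals $\lie h$ over $L^0$. Consequently $\alpha=\beta\otimes\sigma$ for a non-zero holomorphic vector field $\sigma$ on $L$. The zero set of $\sigma$ is preserved by the antipodal map, so $\sigma$ has two simple zeros.

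Locally on $L$ choose a holomorphic section $\xi$ of $\lie q$ with $\beta(\xi)=1$. For a local holomorphic section $w$ of the line bundle $\det\lie k\subset L\times\Lambda^{2n-1}\lie u$, put
\[
Tw=\partial_\sigma w-\xi\cdot w,
\]
where the dot denotes the adjoint action. By (\ref{transport}) and continuity, $Tw$ is a section of $\det\lie k$. It does not depend on the choice of $\xi$, since the nilpotent algebra $\lie h_a$ acts trivially on its top exterior power. At a zero of $\sigma$, the nilpotent operator $\xi$ preserves the fibre of $\det\lie k$, so it annihilates this fibre. Thus $Tw$ vanishes at the zeros of $\sigma$. These are simple, so $\nabla_\sigma=T$ defines a holomorphic connection on $\det\lie k$ over all of $L$. This forces $\deg\lie k=0$, a contradiction.
\eproof

\begin{lemma}\label{qopen}
A quaternionic structure $\cq'$ close enough to an invariant one is standard.
\end{lemma}
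\bproof
By Lemma \ref{algebraic}, the invariant structure is spanned by an invariant hypercomplex structure. Choose a nearby frame of $\cq'$ satisfying the quaternion relations. It identifies the twistor space of $\cq'$ with $M\times S^2$, with the same involution $\tau$ and a nearby complex structure. Lift the diffeomorphism $f$ of Lemma \ref{small} equivariantly to $G\times S^2$, and conjugate the left translations by it. We obtain a holomorphic action of $G$ on the twistor space of $(G,\cq')$. It commutes with $\tau$ and extends the deck action of $\Gamma$.

By Lemma \ref{even}, each generator of this action projects to a vector field on the base. So the action descends to the base. It preserves $\cq'$, because it is complex linear on the normal spaces of the twistor lines. The orbit map $G\to G$ of the point $e$ is equivariant, hence surjective by (\ref{onto}). The action is therefore transitive. Its stabilizers are discrete, and trivial because $G$ is simply connected. The inverse of the orbit map is a marking of $\cq'$.
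\eproof

The last lemma holds on any compact manifold. Its proof is a rescaling argument in the manner of Brody \cite{Brody}.

\begin{lemma}\label{qclosed}
Let $\cq_k\to\cq$ be quaternionic structures, with $\cq_k$ spanned by a hypercomplex structure $H_k$. Then a subsequence of $H_k$ converges to a hypercomplex structure spanning $\cq$.
\end{lemma}
\bproof
For large $k$ the bundles $\cq_k$ and $\cq$ are isomorphic, so $\cq$ is trivial. Choose frames of $\cq_k$ satisfying the quaternion relations and converging to a frame of $\cq$. The twistor spaces become converging complex structures on $M\times S^2$. The holomorphic projection defined by $H_k$ takes the form
\[
p_k(x,a)=R_k(x)a,\qquad R_k:M\to\SO(3).
\]
Put $c_k=\max|dR_k|$. If $c_k$ is bounded, elliptic estimates for the holomorphic maps $p_k$ show that a subsequence of $R_k$ converges smoothly. Then $H_k$ converges, and its limit is integrable.

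Otherwise we may assume that $c_k\to\infty$, and that the maximum is attained at points $x_k$ which converge. In a chart around the limit point, translate $x_k$ to the origin and dilate by $c_k$. The frames converge to a constant frame, and the Christoffel symbols of the connections in Section \ref{twistor} tend to zero. So the twistor spaces converge on compact sets to the twistor space of $\bH^n$,
\[
\bH^n\times S^2=\cp^{2n+1}\setminus\cp^{2n-1}.
\]
Here the twistor lines are projective lines, and $(x,a)\mapsto a$ is the linear projection from $\cp^{2n-1}$. The rescaled maps $p_k$ are uniformly Lipschitz. A subsequence converges smoothly to a holomorphic map $p_\infty(x,a)=R(x)a$ with $dR(0)\neq0$.

By Levi's extension theorem, $p_\infty$ is a rational function on $\cp^{2n+1}$. Write it as a quotient of coprime homogeneous polynomials. Their common zeros lie in $\cp^{2n-1}$. Since $p_\infty$ has degree one on a twistor line, both polynomials are linear, and their common zero set is exactly $\cp^{2n-1}$. Hence $p_\infty$ depends only on $a$. This contradicts $dR(0)\neq0$.
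\eproof

We now prove Theorem \ref{theorem4}. By Lemma \ref{algebraic}, a standard quaternionic structure is spanned by a standard hypercomplex structure. Openness is Lemma \ref{qopen}. Closedness follows from Lemma \ref{qclosed} and Theorem \ref{theorem1}.

For uniqueness, let $p:W\to\cp^1$ come from a standard hypercomplex structure. The canonical bundle $K_W$ is trivial on every fibre of $p$, so it is a pull-back. Restriction to a twistor line gives $K_W^{-1}=p^*\co(2n+2)$. The anticanonical map of $W$ therefore determines $p$ up to a M\"obius transformation. This transformation commutes with the antipodal map, so it is a rotation. The proof of Theorem \ref{theorem4} is complete.

\section{Moduli of Hypercomplex Nilmanifolds}

The following proposition, with Theorems \ref{theorem1} and \ref{theorem4}, gives the first part of Theorem \ref{theorem5}. For the analogous description of invariant complex structures see \cite[Corollary B]{Wehler}.

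\begin{proposition}\label{teich}
Modulo diffeomorphisms homotopic to the identity, the space of standard hypercomplex structures is homeomorphic to $\ch(\lie g)/\Ad G$. For $n\geq2$, the corresponding space of standard quaternionic structures is its quotient by $\SO(3)$.
\end{proposition}
\bproof
By Lemma \ref{liouville} and Proposition \ref{limit}, the map $(\phi,H)\mapsto\phi^*H$ is a homeomorphism from $\cd_e\times\ch(\lie g)$ onto the space of standard hypercomplex structures. The diffeomorphisms of $M$ homotopic to the identity are those which lift to $\cd$. For $\psi\in\cd$, the marking of $\psi^*\phi^*H$ is $x\mapsto\phi\psi(x)g^{-1}$, where $g=\phi\psi(e)$. The corresponding invariant structure is the conjugate of $H$ by $\Ad g$. So the $\cd$-orbit of $(\phi,H)$ is the product of $\cd_e$ with the $\Ad G$-orbit of $H$. This proves the first statement.

The map from standard hypercomplex to standard quaternionic structures is onto, and its fibres are the $\SO(3)$-orbits, by Theorem \ref{theorem4}. It is closed by Lemma \ref{qclosed} and Theorem \ref{theorem1}. This proves the second statement.
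\eproof

From now on $G=H_{4m+1}\times\bR^3$. The bracket is $[x,y]=\omega(x,y)Z$. The kernel of the skew form $\omega$ is the four-dimensional centre $\lie z$, which contains $Z$.

\begin{proposition}\label{transitive}
The group $\Aut(\lie g)$ acts transitively on $\ch(\lie g)$. It has dimension $8m^2+18m+13$, and the stabilizer of a point has dimension $2m^2+3m+1$.
\end{proposition}
\bproof
An almost complex structure $I$ on $\lie g$ is integrable when
\[
\big(\omega(Ix,Iy)-\omega(x,y)\big)Z=\big(\omega(Ix,y)+\omega(x,Iy)\big)IZ .
\]
As $Z$ and $IZ$ are independent, this holds exactly when $I$ preserves $\omega$. For a hypercomplex structure it follows that $\lie z=\bH Z$. On a quaternionic complement of $\lie z$, the form $\omega$ is non-degenerate and invariant under the unit quaternions. It is therefore the real part of a non-degenerate quaternionic skew-Hermitian form. Such a form can be diagonalized, and every non-zero imaginary quaternion can be written as $\overline qiq$. Hence all such forms on $\bH^m$ are equivalent. Any two points of $\ch(\lie g)$ are thus related by a linear map preserving $Z$ and $\omega$, and such a map is an automorphism.

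An automorphism consists of a conformally symplectic map of $\lie g/\lie z$, a linear map $\lie g/\lie z\to\lie z$, and an invertible map of $\lie z$ which multiplies $Z$ by the conformal factor. These contribute $8m^2+2m+1$, $16m$ and $12$ parameters.

The skew-Hermitian forms on $\bH^m$ make up a space of dimension $2m^2+m$. So the isometry group $\SO^*(2m)$ of a non-degenerate one has dimension $2m^2-m$. For an automorphism which is $\bH$-linear, the three contributions are therefore $2m^2-m+1$, $4m$ and $0$.
\eproof

Let $K$ be the stabilizer of a point of $\ch(\lie g)$. The normal subgroup $\Ad G$ has dimension $4m$. It meets $K$ trivially, because $\Ad g-1$ has real rank at most one. Both subgroups are real algebraic, so their product is closed. Hence
\[
\ch(\lie g)/\Ad G=\Aut(\lie g)/(K\cdot\Ad G)
\]
is a homogeneous manifold of dimension
\[
(8m^2+18m+13)-(2m^2+3m+1)-4m=6m^2+11m+12 .
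\]
A non-trivial rotation changes the restriction of a hypercomplex structure to $\lie z$, while $\Ad G$ does not. So $\SO(3)$ acts freely on this manifold, and the quotient has dimension $6m^2+11m+9$.

Finally, fix $H_0\in\ch(\lie g)$. By Theorem \ref{theorem1} and Proposition \ref{transitive}, any deformation of $H_0$ is isomorphic to $(\Gamma\backslash G,\theta^*H_0)$ for an automorphism $\theta$ of $G$. The map $\theta$ identifies this manifold with $(\theta(\Gamma)\backslash G,H_0)$. Theorem \ref{theorem4} gives the same conclusion for quaternionic deformations. This completes the proof of Theorem \ref{theorem5}.

\begin{remark}\label{correction}
{\rm In \cite[Section 5]{GPP} the deformations of the lattice are counted as a family of dimension $6m^2+9m+12$, and it is concluded that they do not exhaust the small deformations. That count takes the group of $\bH$-linear symplectic maps of $\lie g/\lie z$ to be the compact group $\SP(m)$, of dimension $2m^2+m$. Since $\omega$ has type $(1,1)$ for all three complex structures, the group is $\SO^*(2m)$, of dimension $2m^2-m$. The difference accounts for exactly the $2m$ missing parameters.}
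\end{remark}

\begin{remark}
{\rm Theorem \ref{theorem2} cannot be extended to all complex structures on $M$. The examples of Blanchard and Sommese give non-standard complex structures on real tori; see \cite{Cat}. We have not been able to decide whether a nilmanifold can carry a non-standard hypercomplex structure. By Theorems \ref{theorem2} and \ref{theorem3}, none of the complex structures $I_a$ of such an example could be deformation equivalent to an invariant one.}
\end{remark}

\end{document}
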